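\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Resolvent estimates with Lipschitz vector potentials]{$L^p$ resolvent estimates for magnetic Schr\"odinger operators with Lipschitz vector potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^p$ and smoothing resolvent estimate of Cuenin and Kenig holds for every Lipschitz background vector potential in dimensions $n\le4$, below the Sobolev exponent, and that this is false for $n\ge5$. For $n=3$ we reach the Sobolev exponent if the background electric potential is Lipschitz. In all dimensions we allow large rough perturbations. The proof also gives the conjectured spectral cluster bounds for Lipschitz metrics, in weak form at the critical exponent and in strong form at all others.
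\end{abstract}

\maketitle

\section{Introduction}

Uniform $L^{q'}\to L^q$ resolvent bounds, which for the Laplacian go back to \cite{KRS}, control the effect of singular perturbations on the spectrum of a Schr\"odinger operator. For decaying magnetic potentials such bounds can hold up to the real axis; see \cite{DY}, and \cite{EGS,Go} for the related Strichartz and smoothing estimates. Growing potentials typically create eigenvalues, and one then asks for uniformity at a fixed distance from the real axis.

An estimate of the second kind was proved by Koch and Tataru \cite{KT2} for the Hermite operator, and by Cuenin and Kenig \cite{CK} for small rough perturbations of a smooth unbounded electromagnetic background. In \cite{CK} the background vector potential $A_0$ has bounded derivatives of all orders, and all derivatives of its magnetic field decay faster than $|x|^{-1}$. This is Yajima's condition for the short-time dispersive estimate \cite{Ya}, and the same decay is assumed in the recent work \cite{FW}. Whether $A_0\in C^1$ would suffice is asked in \cite[Remark 2.1]{CK}.

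The answer depends on the dimension. For $n\le4$, apart from two endpoint cases, it is enough that $A_0$ be Lipschitz, with no condition on the derivatives of the field. For $n\ge5$ the estimate can fail for every $q>2$, even if $A_0$ is $C^1$ and Lipschitz. In all dimensions we show that decay of one derivative of the field suffices, and that the perturbations may be large.

After rescaling, the problem becomes one about quasimodes of operators with Lipschitz coefficients. The sharp $L^q$ bounds for spectral clusters of Lipschitz metrics were obtained by Smith \cite{Sm} for $q\le\frac{2(n+1)}{n-1}$ and $q=\infty$. Koch, Smith and Tataru \cite{KST} obtained them for $n=2$, with logarithmic losses if $6<q\le8$, and for $q>\frac{6n-2}{n-1}$ if $n\ge3$. To our knowledge the remaining range has stayed open; see also \cite{Cu,CNS}. It contains the exponent $q=6$ that we need for $n=3$. We close this gap, except for the strong type bound at one exponent.

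Section \ref{s:main} contains the hypotheses and the main statements. The quasimode estimate is proved in Section \ref{s:quasi}. We treat the background operator in Section \ref{s:back} and add the perturbations in Section \ref{s:proof}. Section \ref{s:complex} gives an eigenvalue bound for complex potentials. The appendices compare our norms with those of \cite{CK} and present the counterexample.

\medskip
\underline{\bf Notation}
\begin{itemize}
\item $D=-\I\nabla$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\cD=C_c^\infty$.
\item $H^1_c$ is the space of compactly supported $H^1$ functions.
\item $B_R=B(0,R)$, and $2B$ is the concentric double of a ball $B$.
\item $\chi\in\cD(B_2)$ is a real cutoff equal to $1$ on $B_1$, and $\chi_\rho=\chi(\cdot/\rho)$.
\item $dA=(\partial_jA_l-\partial_lA_j)_{j,l}$ is the magnetic field of $A$.
\item $a^W$ is the Weyl quantization of $a$, and $a(x,hD)$ its left quantization.
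\end{itemize}

\section{Assumptions and main result}\label{s:main}

Let $n\ge2$. We study
\[
P=(D+A)^2+V,\qquad A=A_0+A_1,\qquad V=V_0+W+V_1,
\]
with real potentials, as a map from $H^1_{\rm loc}$ to $H^{-1}_{\rm loc}$. Fix $q=2r'\in[2,\infty)$ with
\[
\sigma:=\frac n2\Big(\frac12-\frac1q\Big)\le\frac12 .
\]
For $n\ge3$ this means $q\le 2n/(n-2)$. Put $\Omega_0=B_1$, $\Omega_j=B_{2^j}\setminus B_{2^{j-1}}$, and $\|A\|_*=\sum_{j\ge0}2^j\|A\|_{L^\infty(\Omega_j)}$.

\medskip
\underline{\bf Assumptions on the potentials}
\begin{enumerate}
\item[(H1)] $A_0$ is Lipschitz on $\R^n$.
\item[(H2)] $\nabla V_0$ is Lipschitz on $\R^n$.
\item[(H3)] $W\in L^\infty$ and $V_1\in L^r$.
\item[(H4)] $\inf_{A'\in\cD}\|A_1-A'\|_*<\epsilon_0$, with $\epsilon_0$ as in Theorem \ref{t:main}.
\end{enumerate}
The infimum in (H4) vanishes for every continuous $A_1$ with $\|A_1\|_*<\infty$, however large.

For $z\in\C\setminus\R$ let $\gamma=|\im z|$ and $\kappa(x)=(|z|+\gamma^2|x|^2)^{1/2}$. We use the following norms of Agmon--H\"ormander type:
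\[
\boxed{\begin{aligned}
\|u\|_{\cY(z)}&=\gamma^{\frac12}\|u\|_2+\sup_{R\ge|z|^{-1/2}}R^{-\frac12}\Big(\|\kappa^{\frac12}u\|_{L^2(B_R)}+\|\kappa^{-\frac12}\nabla u\|_{L^2(B_R)}\Big),\\
\|u\|_{\cX(z)}&=\|u\|_{\cY(z)}+\gamma^{\frac12-\sigma}\|u\|_q .
\end{aligned}}
\]
The dual norm $\|f\|_{\cX(z)'}$ is the supremum of $|\langle f,v\rangle|$ over $v\in\cD$ with $\|v\|_{\cX(z)}\le1$. For $f\in H^{-1}_{\rm loc}$ one may equally take $v\in H^1_c$.

\begin{theorem}\label{t:main}
Assume (H1)--(H4) and one of the following:
\begin{enumerate}
\item[(a)] $n\le4$ and $\sigma<1/2$;
\item[(b)] $n=3$, $q=6$, and $V_0$ is Lipschitz;
\item[(c)] $dA_0$ is Lipschitz and $|\nabla dA_0(x)|\lesssim\langle x\rangle^{-1-\delta}$ for some $\delta\in(0,1]$.
\end{enumerate}
Here $\epsilon_0>0$ is a constant depending only on $n$, $q$ and, in case (c), $\delta$. Then for each $\gamma_0>0$ there is $C$ such that
\begin{equation}\label{e:main}
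\|u\|_{\cX(z)}\le C\|(P-z)u\|_{\cX(z)'}
\end{equation}
for all $u\in H^1_c$ and all $z$ with $|\im z|\ge\gamma_0$.
\end{theorem}

\begin{remark}
The main theorem of \cite{CK} is the analogue of \eqref{e:main} for the norm
\begin{equation}\label{e:CKnorm}
\|u\|_X=\|u\|_2+\|\langle x\rangle^{-\frac{1+\mu}2}E_{1/2}u\|_2+\|u\|_q,\qquad E_{1/2}=\big(\langle(x,\xi)\rangle^{1/2}\big)^W,
\end{equation}
where $\mu>0$. By Appendix \ref{a:norms}, that estimate follows from \eqref{e:main}. Its hypotheses imply (H1)--(H4) and (c). They also require $A_0$ to be smooth, $V_1$ and $A_1$ to be small, and $A_1$ to have at least half a derivative. None of this is needed here, except that the discontinuous part of $A_1$ must be small.
\end{remark}

The restriction on the dimension in (a) is sharp.

\begin{theorem}\label{t:counter}
Let $n\ge5$, $0<s\le1$ and $s<n-4$. There is a bounded Lipschitz vector potential $A\in C^{1,s}$ such that, for every $q>2$, the inequality
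\[
\|u\|_q\le C\|((D+A)^2-z)u\|_2,\qquad u\in\cD,\quad \im z=1,
\]
fails for every $C$. For $n\ge6$ one can take $A$ smooth with all derivatives bounded.
\end{theorem}

\begin{remark}
For general Lipschitz $A_0$, two cases remain undecided: $n=q=4$, and $n=3$, $q=6$ with $\nabla V_0$ unbounded.
\end{remark}

\section{Quasimode estimates for Lipschitz coefficients}\label{s:quasi}

Let $p(x,\xi)=\sum g^{jl}(x)\xi_j\xi_l+b(x)\cdot\xi+c(x)$ have real Lipschitz coefficients on $B_2$. Assume that $(g^{jl})$ is uniformly positive definite and that $|\min_\xi p(x,\xi)|$ is bounded away from zero. Constants in this section depend only on $n$, $q$ and these bounds. Set
\[
q_c=\frac{2(n+2)}{n-1},\qquad
\varrho(q)=\max\Big\{n\Big(\frac12-\frac1q\Big)-\frac12,\ \frac{2(n-1)}3\Big(\frac12-\frac1q\Big)\Big\}.
\]
The two expressions agree at $q_c$, and $\varrho(q_c)=2/q_c$.

\begin{theorem}\label{t:quasi}
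Let $0<h\le1$, $u\in H^2(B_2)$ and $N=\|u\|_{L^2(B_2)}+h^{-1}\|p(x,hD)u\|_{L^2(B_2)}$. Then
\[
\|u\|_{L^{q_c,\infty}(B_1)}\lesssim h^{-\varrho(q_c)}N,\qquad \|u\|_{L^q(B_1)}\lesssim h^{-\varrho(q)}N,
\]
the latter for all $q\in[2,\infty)\setminus\{q_c\}$ with $n(\frac12-\frac1q)<2$.
\end{theorem}

We reduce to an evolution equation and mollify its coefficients, as in \cite{Ta,Sm,KST}. Time intervals whose length depends on the height of the solution already occur in \cite{KST}. The new point is that we let the mollification scale depend on the height as well. This gives phase space localization to arbitrary order, which we prove with commuting vector fields in the manner of Klainerman.

Let $d=n-1$. Suppose that a symbol on $\R^d\times\R^d$ is supported in a fixed ball in $\eta$ and that its $\eta$-derivatives up to order $d+2$ are $O(M)$. Then its semiclassical quantization has a kernel of size
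\begin{equation}\label{e:schur}
O\big(Mh^{-d}\langle(y-y')/h\rangle^{-d-2}\big),
\end{equation}
so it has norm $O(M)$ on $L^2$ by Schur's test. For the same reason, commuting it with a Lipschitz function costs $O(Mh)$. If the symbol and its $\eta$-derivatives are Lipschitz in $y$, changing the quantization costs $O(h)$. We use these facts on $\R^n$ too.

Let $a(t,y,\eta)$ be real and supported in a fixed ball in $\eta$. Assume that $a$ and all its $\eta$-derivatives are bounded and Lipschitz in $(t,y)\in\R\times\R^d$, and that $\partial^2_\eta a$ is uniformly definite for $\eta$ in a ball $U$. Fix a real $\Gamma\in\cD(U)$. For $h^{1/3}\le\theta\le1$, let $a_\theta$ be the mollification of $a$ in $y$ at scale $h/\theta$. Then
\begin{equation}\label{e:moll}
|\partial_\eta^\beta(a-a_\theta)|\lesssim h/\theta,\qquad |\partial_y^\alpha\partial_\eta^\beta a_\theta|\lesssim(\theta/h)^{|\alpha|-1}\quad(|\alpha|\ge1).
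\end{equation}
Let $S_\theta(t,s)$ be the unitary propagator of $L_\theta=\partial_t-\I h^{-1}a_\theta^W(t,y,hD_y)$. It preserves the Schwartz space.

\begin{lemma}\label{l:kernel}
If $h\theta^{-2}\le|t-s|\le\theta$, then the kernel of $\Gamma(hD)S_\theta(t,s)\Gamma(hD)$ is $O((\theta/h)^d)$.
\end{lemma}

\begin{proof}
By translation we may take $s=0$ and put the source point at $0$. Fix $\tau\in[h\theta^{-2},\theta]$. Choose a maximal $\theta$-separated set $\{\eta_\nu\}\subset U$ and write $\Gamma=\sum\Gamma_\nu$, where $\Gamma_\nu$ is supported in $B(\eta_\nu,2\theta)$ and $\partial^\alpha\Gamma_\nu=O(\theta^{-|\alpha|})$. Put
\[
w_\nu(t)=S_\theta(t,0)\Gamma_\nu(hD)\delta_0,\qquad v_\nu=\nabla_\eta a(0,0,\eta_\nu),
\]
\[
Y=\frac{y+tv_\nu}{\theta\tau},\qquad Z=\frac{hD_y-\eta_\nu}{\theta}.
\]
Let $\mathcal N(t)$ be the sum of $\|Qw_\nu(t)\|_2$ over all products $Q$ of at most $2d+1$ components of $Y$ and $Z$, including $Q=1$. The function $w_\nu(0)$ is a modulated Schwartz bump of height $(\theta/h)^d$ and width $h/\theta\le\theta\tau$. Hence $\mathcal N(0)\lesssim(\theta/h)^{d/2}$.

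We estimate the commutators of $L_\theta$ with $Y$ and $Z$ for $|t|\le\tau$. First,
\[
[L_\theta,Y]=(\theta\tau)^{-1}\big(v_\nu-(\nabla_\eta a_\theta)^W\big).
\]
The symbol $\nabla_\eta a_\theta(t,y,\eta)-\nabla_\eta a(0,0,\eta)$ and its $\eta$-derivatives are $O(\theta+|y|)$. Moreover $|y|\lesssim\theta(1+|Y|)$ and $|\nabla_\eta a(0,0,\eta)-v_\nu|\lesssim|\eta-\eta_\nu|$. The weighted form of \eqref{e:schur} and Plancherel's theorem therefore give
\[
\|[L_\theta,Y]w\|_2\lesssim\tau^{-1}(\|w\|_2+\|Yw\|_2+\|Zw\|_2).
\]
Every other iterated commutator, with $\beta$ counting the $Y$'s and $\alpha$ the $Z$'s, is a unimodular multiple of
\[
h^{-1}\Big(\frac h{\theta\tau}\Big)^{|\beta|}\Big(\frac h\theta\Big)^{|\alpha|}(\partial_y^\alpha\partial_\eta^\beta a_\theta)^W .
\]
If $|\alpha|\ge1$, its norm is $O(\theta^{-1})$ by \eqref{e:moll}. If $\alpha=0$ and $|\beta|\ge2$, its norm is $O(h\theta^{-2}\tau^{-2})$. Both are $O(\tau^{-1})$.

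Since $L_\theta w_\nu=0$, Leibniz's rule yields $\|L_\theta Qw_\nu(t)\|_2\lesssim\tau^{-1}\mathcal N(t)$ for each $Q$. By unitarity and Gronwall's inequality, $\mathcal N(t)\lesssim(\theta/h)^{d/2}$ for $|t|\le\tau$. Now apply the Sobolev inequality $\|w\|_\infty\lesssim(\theta/h)^{d/2}\sum_{|\alpha|\le d}\|Z^\alpha w\|_2$ to $Y^\beta w_\nu$ with $|\beta|\le d+1$. We get
\[
|w_\nu(t,y)|\lesssim(\theta/h)^d\Big\langle\frac{y+tv_\nu}{\theta\tau}\Big\rangle^{-d-1}.
\]
As $\partial_\eta^2a$ is definite on $U$, we have $|v_\nu-v_{\nu'}|\gtrsim|\eta_\nu-\eta_{\nu'}|$. So for $|t|=\tau$ the sum over $\nu$ is $O((\theta/h)^d)$. The remaining factor $\Gamma(hD)$ is bounded on $L^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quasi}]
\emph{Step 1: reduction to an evolution equation.} Write $\|u\|_{H_h^2}=\|\langle hD\rangle^2u\|_2$. By interior elliptic estimates and a partition of unity, we may assume that $u$ is supported in a small ball $B(x_0,r_0)$ and that
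\begin{equation}\label{e:loc}
\|u\|_{H^2_h}+h^{-1}\|p(x,hD)u\|_2\lesssim N.
\end{equation}
Extend the coefficients to $\R^n$ by composing them with the nearest point map onto this ball. They then differ from their values at $x_0$ by $O(r_0)$.

The set $\{p(x_0,\cdot)=0\}$ is empty or an ellipsoid. Choose finitely many cutoffs $\psi_j(\xi)$ with small supports whose sum is $1$ near this set. Their size is fixed first, and $r_0$ afterwards. Since $[p(x,hD),\psi_j(hD)]$ is $O(h)$ from $H^2_h$ to $L^2$, the functions $\psi_j(hD)u$ and $u_e=u-\sum\psi_j(hD)u$ satisfy \eqref{e:loc}. On the Fourier support of $u_e$ we have $|p(x_0,\xi)|\gtrsim\langle\xi\rangle^2$. For small $r_0$ it follows that $\|u_e\|_{H^2_h}\lesssim hN$. By Sobolev embedding $\|u_e\|_q\lesssim h^{1-n(1/2-1/q)}N$, which is better than required, also for $q=q_c$.

Let $v=\psi_j(hD)u$. After a rotation, write $x=(t,y)$ and $\xi=(\xi_1,\eta)$. Near the support of $\psi_j$ we can factor
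\[
p(x,\xi)=e(x,\xi)\big(\xi_1-a(t,y,\eta)\big),\qquad |e|\gtrsim1,
\]
where $e$ and $a$ are smooth functions of $\xi$ and of the coefficients of $p$. Ellipsoids are strictly convex, so after a cutoff in $\eta$ the symbol $a$ is as in Lemma \ref{l:kernel}, and we can choose $\Gamma$ with $\Gamma(hD_y)v=v$. Take $\tilde\psi=1$ on the support of $\psi_j$ and apply $(\tilde\psi/e)(x,hD)$ to $p(x,hD)v$. Moving the coefficients of $p$ to the left and passing to the Weyl quantization costs $O(hN)$. Thus
\[
(hD_t-a^W)v=hf,\qquad\|v\|_2+\|f\|_2\lesssim N.
\]
The energy estimate gives $\sup_t\|v(t)\|_2\lesssim N$. Bernstein's inequality then gives $\|v\|_\infty\lesssim h^{-d/2}N$.

\emph{Step 2: level sets.} Let $h^{1/3}\le\theta\le1$, let $J$ be an interval of length $\theta$, and let $F\subset J\times\R^d$ have finite measure. For $|\phi|\le\mathbf 1_F$ and $s\in J$,
\begin{equation}\label{e:TT}
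\Big\|\int_JS_\theta(s,t)\Gamma(hD)\phi(t)\,dt\Big\|_2^2\lesssim h\theta^{-2}|F|+(\theta/h)^d|F|^2 .
\end{equation}
Indeed, expand the square as an integral over $(t,t')$. Use unitarity where $|t-t'|\le h\theta^{-2}$ and Lemma \ref{l:kernel} elsewhere.

By \eqref{e:moll}, $L_\theta v=\I f+\I h^{-1}(a-a_\theta)^Wv$ has norm $O(N)$ in $L^1(J;L^2)$. Duhamel's formula, the identity $v=\Gamma(hD)v$ and \eqref{e:TT} give
\[
\int_F|v|\lesssim N\big(h^{1/2}\theta^{-1}|F|^{1/2}+(\theta/h)^{d/2}|F|\big).
\]
Let $\alpha=C_1(\theta/h)^{d/2}N$ and $F=\{|v|>\alpha\}\cap(J\times\R^d)$. If $C_1$ is large, the last term can be absorbed, and $|F|\lesssim h\theta^{-2}(N/\alpha)^2$. Summing over $O(\theta^{-1})$ intervals and using $q_c=2+6/d$, we find
\begin{equation}\label{e:level}
\big|\{|v|>\alpha,\ |t|\le1\}\big|\lesssim h\theta^{-3}(N/\alpha)^2\approx h^{-2}(N/\alpha)^{q_c}.
\end{equation}
This holds for every $\alpha>0$. If the corresponding $\theta$ is below $h^{1/3}$, it follows from Chebyshev's inequality. If $\theta>1$, the set is empty. The weak type bound is proved.

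For $q>q_c$, integrate \eqref{e:level} against $\alpha^{q-1}d\alpha$ up to $\alpha=C_1h^{-d/2}N$. For $2<q<q_c$, use Chebyshev's inequality for $\alpha\le h^{-d/3}N$ and \eqref{e:level} for larger $\alpha$. In both cases the result is $O(h^{-q\varrho(q)}N^q)$. The case $q=2$ is trivial.
\end{proof}

\begin{corollary}\label{c:cluster}
Let $M$ be a closed $n$-manifold with a Lipschitz metric $g$. If $u$ lies in the spectral subspace of $\sqrt{-\Delta_g}$ for $[\lambda,\lambda+1]$, $\lambda\ge1$, then $\|u\|_q\lesssim\lambda^{\varrho(q)}\|u\|_2$ for all $q\in[2,\infty]\setminus\{q_c\}$. At $q=q_c$ the same bound holds for the $L^{q_c,\infty}$ norm.
\end{corollary}

\begin{proof}
We have $u\in H^2$ and $\|(\Delta_g+\lambda^2)u\|_2+\|\nabla u\|_2\lesssim\lambda\|u\|_2$. Theorem \ref{t:quasi} therefore applies in coordinate charts, with $h=1/\lambda$ and $p=\sum g^{jl}\xi_j\xi_l-1$. This settles $q\le q_c$. For $q>q_c$, interpolate with the bound $\|u\|_\infty\lesssim\lambda^{(n-1)/2}\|u\|_2$ of \cite{Sm}.
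\end{proof}

These are the exponents identified as best possible in \cite{KST}. Combined with \cite[Theorem 2.1]{Cu}, the case $n=3$, $q=6$ yields the uniform Sobolev inequality $\|u\|_6\lesssim\|(\Delta_g+(\lambda+\I)^2)u\|_{6/5}$ for Lipschitz metrics.

\section{$L^{q'}\to L^q$ and smoothing estimates}\label{s:back}

Let $\Pi=D+A_0$ and $P_0=\Pi^2+V_0$. In this section $V_0$ is smooth and
\begin{equation}\label{e:norm}
|A_0(0)|+|V_0(0)|+|\nabla V_0(0)|\le1,\quad|\nabla A_0|\le1,\quad|\partial^\alpha V_0|\le1\quad(|\alpha|=2,3).
\end{equation}
In case (b) we also assume $|\nabla V_0|\le1$. In case (c) we assume that $A_0$ is smooth and that
\begin{equation}\label{e:yajima}
|\partial^\alpha A_0|+\langle x\rangle^{1+\delta}|\partial^\alpha dA_0|+|\partial^\alpha\nabla V_0|\le C_\alpha\qquad(|\alpha|\ge1),
\end{equation}
with $C_\alpha\le1$ for the finitely many $\alpha$ that enter the proof of Theorem \ref{t:LpLq}. All constants depend only on $n$, $q$ and $\delta$. These conditions are preserved, for $\gamma\ge1$, by the dilation
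\begin{equation}\label{e:dil}
A\mapsto\gamma^{-1/2}A(\gamma^{-1/2}x),\qquad V\mapsto\gamma^{-1}V(\gamma^{-1/2}x),\qquad z\mapsto z/\gamma .
\end{equation}

We further assume that $V_0$ is bounded, but no estimate will depend on its supremum. Then $P_0$ is self-adjoint with form domain $\{u\in L^2:\Pi u\in L^2\}$, and its operator domain lies in $H^2_{\rm loc}$. The form domain embeds in $L^q$ by the diamagnetic inequality. So $G(z)=(P_0-z)^{-1}$ is bounded from $L^{q'}$ to $L^q$, and our task is to bound its norm.

Write $E=\re z$. For a real weight $\omega$, integration by parts gives
\begin{equation}\label{e:lag}
\int\omega|\Pi u|^2=\re\langle(P_0-z)u,\omega u\rangle+\int\big(\tfrac12\Delta\omega+\omega(E-V_0)\big)|u|^2 .
\end{equation}
For a real vector field $m$ and the symmetric operator $M=m\cdot\Pi-\frac\I2\dv m$ we have the magnetic virial identity (cf.\ \cite{FV})
\begin{equation}\label{e:vir}
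\begin{split}
2\im\langle P_0u,Mu\rangle={}&2\re\sum_{j,l}\int\partial_jm_l\,\Pi_ju\,\overline{\Pi_lu}\\
&-\int\big(\tfrac12\Delta\dv m+m\cdot\nabla V_0\big)|u|^2+O\Big(\int|m||u||\Pi u|\Big).
\end{split}
\end{equation}
The last term is the contribution of $dA_0$. By approximation, both identities are valid for Lipschitz potentials.

\begin{lemma}\label{l:local}
Assume (a) or (b). Let $B=B(y,\ell)$ and $k^{-1}\lesssim\ell\lesssim k$. Suppose that $|V_0-E|\lesssim k^2$ and $|\nabla V_0|\lesssim k^2/\ell$ on $2B$. Suppose also that $|V_0-E|\gtrsim k^2$ on $2B$, or that $k\ell\lesssim1$. Then, with $T=\ell/k$,
\[
\|u\|_{L^q(B)}\lesssim T^{-\sigma}\big(\|u\|_{L^2(2B)}+T\|(P_0-E)u\|_{L^2(2B)}\big).
\]
\end{lemma}

\begin{proof}
After a linear gauge transformation, $A_0(y)=0$. Rescale $B$ to $B_1$ and put $h=(k\ell)^{-1}$. Then $k^{-2}(P_0-E)$ becomes $p(x,hD)+O(h)$, where $p=|\xi+\tilde A|^2+\tilde V$ and $\tilde A,\tilde V$ have bounded Lipschitz norms. The claim becomes $\|u\|_{L^q(B_1)}\lesssim h^{-\sigma}N$, with $N$ as in Theorem \ref{t:quasi}. For $h\approx1$ this is elliptic regularity. Otherwise $|\tilde V|\gtrsim1$ and that theorem applies. It suffices because
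\[
\varrho(q)=\max\Big\{2\sigma-\frac12,\ \frac{4(n-1)}{3n}\sigma\Big\}\le\sigma\qquad\text{if }n\le4,\ \sigma\le\tfrac12 .
\]
The exponent $q_c$ is allowed only for $n=2,3$, and there it follows by interpolation between nearby exponents.
\end{proof}

To sum these local bounds we must deal with the turning surface $V_0=E$. We decompose space near it as in \cite{KT1}.

\begin{proposition}\label{p:L2Lq}
In case (a), $\|u\|_q\lesssim N:=\|u\|_2+\|(P_0-E)u\|_2$ for all $E\in\R$ and all $u$ in the domain of $P_0$.
\end{proposition}

\begin{proof}
Let $f=(P_0-E)u$. The function $\lambda(x)=(1+|\nabla V_0|^2+|V_0-E|)^{1/2}$ has a bounded gradient. For small $c$, take a partition of unity $\{\phi_j\}$ adapted to balls $B^j=B(y_j,c\lambda(y_j))$ whose doubles have bounded overlap. By \eqref{e:lag},
\[
\|[P_0,\phi_j]u\|_2\lesssim\|u\|_{L^2(2B^j)}+\|f\|_{L^2(2B^j)}.
\]
Since $q\ge2$, we may thus assume that $u$ is supported in a single ball $B=B(y,c\lambda)$, where now $\lambda=\lambda(y)$. Let $K$ be a large constant, to be fixed below. If $\lambda\le K$ or $|V_0(y)-E|\ge\lambda^2/3$, Lemma \ref{l:local} with $k=\lambda$ finishes the proof.

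Otherwise $|\nabla V_0(y)|\ge\lambda/2$, and $L:=\sup_B|\nabla V_0|\approx\lambda$. If $c$ is small in terms of $\sigma$, then after a rotation $-\partial_1V_0\ge(\frac12+\sigma)L$ on $B$. Define
\[
\psi=\big((V_0-E)^2+K^2\lambda^{4/3}\big)^{1/2},\qquad w=(\lambda^2/\psi)^\sigma,\qquad\omega=w/\psi,
\]
and put $I=\int w|u|^2$, $J=\int\omega|\Pi u|^2$. On $2B$ we have $K\lambda^{2/3}\le\psi\lesssim\lambda^2$ and $|\nabla\psi|\lesssim\lambda$.

Cover $B$ by balls $B(x,c'\psi(x)/\lambda)$, with $c'$ small, whose doubles lie in $2B$ and have bounded overlap. On each of them Lemma \ref{l:local} applies with $k=\psi(x)^{1/2}$. Indeed, $k\ell\approx1$ if $\psi(x)\le2K\lambda^{2/3}$, and $|V_0-E|\approx k^2$ otherwise. Since $T^{-2\sigma}\approx w$ and $T\lesssim1$, summation gives $\|u\|_q^2\lesssim I+N^2$.

It remains to bound $I$. Take $m=L^{-1}w\,(1,0,\dots,0)$. On $B$,
\[
|\nabla m|\le\sigma\omega,\qquad-m\cdot\nabla V_0\ge(\tfrac12+\sigma)w,\qquad|m|^2\lesssim\omega\le w^{1/2},
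\]
and by \eqref{e:norm}
\[
|\Delta\omega|+|\Delta\dv m|\lesssim w(\lambda^2\psi^{-3}+\psi^{-1})\lesssim K^{-1}w .
\]
The constants here do not depend on $K$. In particular $\|Mu\|_2\lesssim(I+J)^{1/2}$. Now \eqref{e:lag} and \eqref{e:vir} give
\begin{align*}
J&\le(1+CK^{-1})I+NI^{1/2},\\
(\tfrac12+\sigma)I&\le2\sigma J+CK^{-1}I+CN(I+J)^{1/2}.
\end{align*}
Since $2\sigma<\frac12+\sigma$, we obtain $I\lesssim N^2$ for large $K$.
\end{proof}

The next estimate holds in every dimension and uses only \eqref{e:norm}. When $|\im z|=1$ we drop $z$ from the notation for the norms. Note that multiplication by a bounded Lipschitz function is bounded on $\cX$.

\begin{theorem}[Smoothing estimate]\label{t:smooth}
Let $|\im z|=1$, $u\in H^1_{\rm loc}$, $\|u\|_\cX<\infty$ and $f=(P_0-z)u$. Then
\[
\|u\|_\cY^2\lesssim\cR^2:=\|u\|_2^2+\|f\|_{\cX'}\|u\|_\cX .
\]
\end{theorem}

\begin{proof}
Let $k=|z|^{1/2}$. By \eqref{e:norm}, $|A_0|\lesssim\kappa$ and $|V_0-E|\lesssim\kappa^2$. Using \eqref{e:lag} with $\omega=\kappa^{-2}\chi_\rho^2$ and letting $\rho\to\infty$, we get $\|\kappa^{-1}\nabla u\|_2\lesssim\cR$. This bounds the terms with $R\gtrsim k$ in the definition of $\cY$. So we may assume that $k$ is large and $k^{-1}\le R\le ck$, with $c$ small.

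Let $\zeta=\chi_{ck}$ and $v=\zeta u$. Then $(P_0-z)v-\zeta f$ and $k^{-1}\nabla v$ are $O(\cR)$ in $L^2$. Compose the potentials with the nearest point map onto $\overline{B_{2ck}}$. This does not change $P_0v$, and it gives on all of $\R^n$
\[
|A_0|\le k/10,\qquad|V_0|\le k^2/10,\qquad|\nabla A_0|\le1,\qquad|\nabla V_0|\lesssim k.
\]
Put $\beta=\chi_{4k}(D)$ if $E>0$ and $\beta=0$ otherwise. Split $v=v_1+v_2$ with $v_1=\beta v$. As in \eqref{e:schur}, $\|[P_0,\beta]v\|_2\lesssim\|v\|_2+k^{-1}\|\nabla v\|_2$. Hence
\[
(P_0-z)v_1=\beta\zeta f+g_1,\qquad(P_0-z)v_2=(1-\beta)\zeta f+g_2,\qquad\|g_j\|_2\lesssim\cR .
\]

We need the following observation. Suppose that $S$ and $k^{-1}\nabla S$ have kernels of size $O(k^n\langle k(x-y)\rangle^{-n-2})$. Then
\begin{equation}\label{e:bounded}
\|\zeta Sv\|_\cX\lesssim\|u\|_\cX .
\end{equation}
Indeed, $\kappa\approx k$ on the support of $\zeta$, and translation by $y$ increases the norm $\sup_{R\ge1/k}R^{-1/2}\|\cdot\|_{L^2(B_R)}$ by at most a factor $(1+k|y|)^{1/2}$.

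Either $E<0$ or $v_2$ has frequencies at least $4k$. In both cases, by \eqref{e:bounded},
\[
k^2\|v_2\|_2^2+\|\nabla v_2\|_2^2\lesssim\re\langle(P_0-z)v_2,v_2\rangle\lesssim|\langle f,\zeta(1-\beta)^2v\rangle|+\cR^2\lesssim\cR^2 .
\]
This suffices for $v_2$, since $R\ge1/k$.

For $v_1$ we may assume $E>0$, so that $E-V_0\ge k^2/2$. We use the Morawetz multiplier
\[
m=k^{-1}x(R^2+|x|^2)^{-1/2},\qquad\omega=k^{-1}R^2(R^2+|x|^2)^{-3/2}.
\]
The symmetric matrix $\nabla m$ is at least $\omega$, and $|\Delta\omega|+|\Delta\dv m|\lesssim R^{-2}\omega$. Also $|m|\le1/k$ and $|\dv m|+\omega\lesssim1$. Thus \eqref{e:bounded} applies to $S=\beta M\beta$ and $S=\beta\omega\beta$, and $\|Mv_1\|_2\lesssim\|u\|_2$. From \eqref{e:vir} and \eqref{e:lag} we obtain
\[
\int\omega|\Pi v_1|^2\lesssim R^{-2}\int\omega|v_1|^2+\cR^2,
\]
\[
k^2\int\omega|v_1|^2\lesssim\int\omega|\Pi v_1|^2+R^{-2}\int\omega|v_1|^2+\cR^2 .
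\]
If $R\ge C/k$ with $C$ large, it follows that $\int\omega(k^2|v_1|^2+|\nabla v_1|^2)\lesssim\cR^2$. This is the required bound, because $\omega\approx(kR)^{-1}$ on $B_R$. The range $1/k\le R\le C/k$ follows from the case $R=C/k$.
\end{proof}

Let $\Lambda=\|G(z)\|_{L^{q'}\to L^q}$, where $|\im z|=1$. For $g\in\cD$, the function $v=G(z)g$ lies in the form domain, so $\|v\|_\cX<\infty$. Moreover $\|v\|_2^2=|\im\langle g,v\rangle|\le\Lambda\|g\|_{q'}^2$. Theorem \ref{t:smooth} gives $\|v\|_\cY^2\lesssim\|g\|_{q'}(\|v\|_\cY+\Lambda\|g\|_{q'})$, and hence
\begin{equation}\label{e:half}
\|G(z)g\|_\cY\lesssim(1+\Lambda)^{1/2}\|g\|_{q'} .
\end{equation}

At the Sobolev exponent we will combine \eqref{e:half} with the following lemma, which is in the spirit of Christ and Kiselev \cite{ChK}.

\begin{lemma}\label{l:ck}
Let $2<q<\infty$ and let $S:L^{q'}(\R^n)\to L^q(\R^n)$ be bounded. Suppose that $\mathbf 1_BS\mathbf 1_{(2B)^c}$ and $\mathbf 1_{(2B)^c}S\mathbf 1_B$ have norm at most $C_2$ for every ball $B$. Then $\|S\|\le C_{n,q}C_2$.
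\end{lemma}

\begin{proof}
Let $\|f\|_{q'}=\|g\|_{q'}=1$, and let $\nu$ be the probability measure with density $\frac12(|f|^{q'}+|g|^{q'})$. For any set $F$,
\[
|\langle S\mathbf 1_Ff,\mathbf 1_Fg\rangle|\le\|S\|\,\nu(F)^{2/q'} .
\]
The same holds if $\mathbf 1_Ff$ and $\mathbf 1_Fg$ are restricted further. The function $\rho\mapsto\sup_y\nu(B(y,\rho))$ is continuous and increases from $0$ to $1$. So for $0<\epsilon<1$ there is a ball $B$ with $\nu(B)\ge\epsilon/2$ and $\nu(2B)\le C_n\epsilon$. Split $\R^n\times\R^n$ into
\[
B\times(2B)^c,\quad(2B)^c\times B,\quad B^c\times B^c,\quad B\times2B,\quad(2B\setminus B)\times B .
\]
This gives
\[
\|S\|\le2C_2+\|S\|\big((1-\epsilon/2)^{2/q'}+2(C_n\epsilon)^{2/q'}\big).
\]
Since $2/q'>1$, the bracket is less than $1$ for small $\epsilon$.
\end{proof}

\begin{theorem}[$L^{q'}\to L^q$ estimate]\label{t:LpLq}
In each of the cases (a), (b), (c) we have $\Lambda\lesssim1$.
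\end{theorem}

\begin{proof}
(a) Proposition \ref{p:L2Lq} and the dilation \eqref{e:dil} show that
\[
\|G(E\pm\I\gamma)\|_{L^2\to L^q}=\|G(E\mp\I\gamma)\|_{L^{q'}\to L^2}\lesssim\gamma^{\sigma-1},\qquad\gamma\ge1 .
\]
By the resolvent identity,
\[
G(E\pm\I)=\mp\I\sum_{j\ge0}2^j\,G(E\pm\I2^j)\,G(E\pm\I2^{j+1}).
\]
The $j$th term has norm $O(2^{j(2\sigma-1)})$ from $L^{q'}$ to $L^q$, and $\sigma<1/2$.

(b) We claim that for every ball $B$,
\begin{equation}\label{e:off}
\|\mathbf 1_BG(z)\mathbf 1_{(2B)^c}\|_{L^{6/5}\to L^6}\lesssim(1+\Lambda)^{1/2}.
\end{equation}
Since $G(z)^*=G(\bar z)$, Lemma \ref{l:ck} then gives $\Lambda\lesssim(1+\Lambda)^{1/2}$. As $\Lambda$ is finite, this proves the theorem.

A translation, a linear gauge transformation and a common real shift of $V_0$ and $z$ reduce \eqref{e:off} to the case $B=B_\ell$, $A_0(0)=0$, $V_0(0)=0$. These operations preserve $\Lambda$ and, since $|\nabla V_0|\le1$, also \eqref{e:norm}. Let $g\in\cD$ vanish on $2B$ and put $v=G(z)g$, so that $(P_0-E)v=\pm\I v$ on $2B$. By \eqref{e:half} it suffices to show $\|v\|_{L^6(B)}\lesssim\|v\|_\cY$. Let $k=|z|^{1/2}$.

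If $\ell\le1/k$, the Sobolev inequality on $B_{1/k}$ gives
\[
\|v\|_{L^6(B)}\lesssim k\|v\|_{L^2(B_{1/k})}+\|\nabla v\|_{L^2(B_{1/k})}\lesssim\|v\|_\cY .
\]
If $1/k\le\ell\le k$, then $|V_0|\le2k$ on $2B$, and Lemma \ref{l:local} gives
\[
\|v\|_{L^6(B)}\lesssim(k/\ell)^{1/2}\|v\|_{L^2(2B)}\lesssim\|v\|_\cY .
\]
If $\ell\ge k$, put $k(x)=|z-V_0(x)|^{1/2}$. This function has Lipschitz constant $1/2$, so $k(x)\le3\ell/2$ on $B$. Cover $B$ by balls $B(x,k(x)/4)$, $x\in B$, whose doubles have bounded overlap. The doubles lie in $2B$. Applying Lemma \ref{l:local} to each ball and summing, we get $\|v\|_{L^6(B)}\lesssim\|v\|_2$.

(c) Here we quote \cite[Theorem 3.1]{CK}, which rests on \cite{Ya}. It states that under \eqref{e:yajima}, $\|u\|_q\le C\|(P_0-z)u\|_{q'}$ for $u\in\cD$ and $|\im z|=1$, where $C$ depends on $n,q,\delta$ and finitely many $C_\alpha$. For $g\in\cD$ the function $v=G(z)g$ is smooth, and $v$ and $\Pi v$ decay exponentially in $L^2$ by the Combes--Thomas estimate. Apply the quoted inequality to $\chi_\rho v$ and let $\rho\to\infty$.
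\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\begin{proof}[Proof for $P_0$ as in Section \ref{s:back} and $|\im z|=1$]
Let $u\in H^1_c$ and $f=(P_0-z)u$. For $g\in\cD$ and large $\rho$, Theorem \ref{t:LpLq} and \eqref{e:half} give
\[
|\langle u,g\rangle|=|\langle f,\chi_\rho G(\bar z)g\rangle|\lesssim\|f\|_{\cX'}\|g\|_{q'} .
\]
Hence $\|u\|_q\lesssim\|f\|_{\cX'}$. Also $\|u\|_2^2=|\im\langle f,u\rangle|\le\|f\|_{\cX'}\|u\|_\cX$. Theorem \ref{t:smooth} now yields
\begin{equation}\label{e:base}
\|u\|_\cX\le C_0\|(P_0-z)u\|_{\cX'},\qquad C_0=C_0(n,q,\delta).\qedhere
\end{equation}
\end{proof}

Under \eqref{e:norm} we have $|\Pi u|\lesssim|\nabla u|+\kappa|u|$. The Cauchy--Schwarz inequality on each $\Omega_j$ gives
\[
\int|A_1|\,|\Pi u|\,|v|\lesssim\|A_1\|_*\|u\|_\cY\|v\|_\cY .
\]
Since $P-P_0=A_1\cdot\Pi+\Pi\cdot A_1+|A_1|^2+W+V_1$, H\"older's inequality then shows that for $|\im z|=1$,
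\begin{equation}\label{e:pert}
\|(P-P_0)u\|_{\cX'}\lesssim\big(\|A_1\|_*+\|A_1\|_*^2+\|W\|_\infty+\|V_1\|_r\big)\|u\|_\cX .
\end{equation}

\begin{proof}[Proof in the general case]
\emph{Step 1: rearranging the potentials.} Let $\phi\in\cD$ be an even mollifier. By (H2), $V_0-\phi*V_0$ is bounded. We move it into $W$, so that $V_0$ becomes smooth with bounded derivatives of order at least two. As $u$ has compact support, we may also replace $V_0$ by $\chi_\rho V_0$ with $\rho$ large. The bounds on the derivatives, including the Lipschitz bound in case (b), are uniform in $\rho$.

In case (c) we also smooth $A_0$. With $F=dA_0$,
\[
A_{0,j}(x)-A_{0,j}(x-y)=\int_0^1\sum_ly_lF_{lj}(x-sy)\,ds+\partial_j\int_0^1y\cdot A_0(x-sy)\,ds .
\]
Integrating against $\phi(y)$ gives $A_0=\phi*A_0+b+\nabla\varphi$. Since $\phi$ is even, $F(x-sy)$ may be replaced by $F(x-sy)-F(x)$ in the formula for $b$. So $b$ is continuous and $O(\langle x\rangle^{-1-\delta})$, and adding it to $A_1$ preserves (H4). The gradient $\nabla\varphi$ is bounded, so conjugation by $\e^{\I\varphi}$ removes it and changes the norms by bounded factors. The new background $\phi*A_0$ satisfies \eqref{e:yajima} with some constants $C_\alpha$.

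In all cases, we now move an element of $\cD$ from $A_1$ to $A_0$ and a bounded function from $V_1$ to $W$. This achieves $\|A_1\|_*<\epsilon_0$ and $\|V_1\|_r<\epsilon_0$.

\emph{Step 2: large $|\im z|$.} Apply \eqref{e:dil} with $\gamma=|\im z|\ge1$, and replace $u$ by $u(\gamma^{-1/2}x)$. Both sides of \eqref{e:main} are multiplied by $\gamma^{n/4-1/2}$, so we are reduced to $|\im z|=1$. The dilation increases $\|A_1\|_*$ by at most an absolute factor. It does not increase $\|V_1\|_r$, because $r\ge n/2$. It multiplies $\|W\|_\infty$, and each quantity required to be at most $1$ in Section \ref{s:back}, by at most $\gamma^{-1/2}$.

Hence there is $\gamma_1$, depending on the potentials, such that for $\gamma\ge\gamma_1$ the dilated background is as in Section \ref{s:back} and $\|W\|_\infty<\epsilon_0$. The constants in \eqref{e:base} and \eqref{e:pert} do not depend on the potentials. So if $\epsilon_0$ is small in terms of $n,q,\delta$, these two estimates imply \eqref{e:main} for $|\im z|\ge\gamma_1$.

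\emph{Step 3: $\gamma_0\le|\im z|\le\gamma_1$.} Let $z_1=\re z+\I\gamma_1$ and $f=(P-z)u$. The norms $\cX(z)$ and $\cX(z_1)$ are equivalent, uniformly in $\re z$. Step 2 therefore gives
\[
\|u\|_{\cX(z)}\lesssim\|f\|_{\cX(z)'}+\|u\|_2 .
\]
Since the potentials are real, $\gamma_0\|u\|_2^2\le|\im\langle f,u\rangle|\le\|f\|_{\cX(z)'}\|u\|_{\cX(z)}$. The last two inequalities imply \eqref{e:main}.
\end{proof}

\section{Application to complex-valued potentials}\label{s:complex}

The argument of \cite[Section 5]{CK} now yields an eigenvalue bound for all the operators in Theorem \ref{t:main}.

\begin{corollary}
Let $P$, $\gamma_0$ and $C$ be as in Theorem \ref{t:main}, and let $U\in L^r(\R^n;\C)$. Suppose that $(P+U)u=zu$ for some nonzero $u\in L^2\cap H^1_{\rm loc}$, and that $|\im z|\ge\gamma_0$. Then
\[
|\im z|^{1-\frac n{2r}}\le C\|U\|_r .
\]
\end{corollary}

\begin{proof}
By \eqref{e:main} and H\"older's inequality,
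\[
\|\chi_\rho u\|_{\cX(z)}\le C\gamma^{2\sigma-1}\|U\|_r\|\chi_\rho u\|_{\cX(z)}+C\|[P,\chi_\rho]u\|_{\cX(z)'} ,
\]
and $2\sigma=n/(2r)$. Moving the commutator onto the test function and using $|A|\lesssim\langle x\rangle$, we see that the last norm is at most $C_z\|u\|_{L^2(|x|\ge\rho)}$. This tends to zero as $\rho\to\infty$. So $C\gamma^{2\sigma-1}\|U\|_r<1$ would force $u=0$.
\end{proof}

\appendix

\section{Comparison of the norms}\label{a:norms}

We show that the norm \eqref{e:CKnorm} satisfies $\|u\|_X\lesssim\|u\|_{\cX(z)}$, uniformly for $|\im z|\ge\gamma_0$. By duality, $\|f\|_{\cX(z)'}\lesssim\|f\|_{X'}$ follows.

Only the middle term of \eqref{e:CKnorm} needs an argument. Let $w=\langle x\rangle^{-(1+\mu)/2}$ and $b=\langle(x,\xi)\rangle^{1/2}/(\langle x\rangle^{1/2}+\langle\xi\rangle^{1/2})$. The symbol $b$ has order zero for the metric $\langle x\rangle^{-2}dx^2+\langle\xi\rangle^{-2}d\xi^2$. In the Weyl calculus of this metric,
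\[
wE_{1/2}=b^W\big(\langle D\rangle^{1/2}+\langle x\rangle^{1/2}\big)w
\]
modulo an $L^2$-bounded operator. Hence $\|wE_{1/2}u\|_2\lesssim\|wu\|_{H^{1/2}}+\|u\|_2$.

Decompose $u=\sum u_R$ smoothly over $R=2^j|z|^{-1/2}$, $j\ge0$, where $u_R$ is supported in $|x|\approx R$, or in $|x|\le2R$ for $j=0$. On this support $\kappa$ is comparable to a constant $\kappa_R\gtrsim1+1/R$. Therefore
\[
\kappa_R^{1/2}\|wu_R\|_2+\kappa_R^{-1/2}\|wu_R\|_{H^1}\lesssim R^{1/2}\langle R\rangle^{-\frac{1+\mu}2}\|u\|_{\cY(z)} .
\]
By interpolation, $\|wu_R\|_{H^{1/2}}$ obeys the same bound, which is summable in $R$.

\section{Proof of Theorem \ref{t:counter}}

We adapt the example of Smith and Sogge \cite{SS} for rough metrics. Write $x=(x_1,x')$ and let
\[
A=(b(x'),0,\dots,0),\qquad b(x')=|x'|^{1+s}\chi(x').
\]
For $s=1$, which is allowed when $n\ge6$, this potential is smooth with bounded derivatives. Let $\phi$ be the ground state of $-\Delta+2|x'|^{1+s}$ on $\R^{n-1}$, with eigenvalue $e_0$. Both $\phi$ and $\nabla\phi$ decay rapidly. For large $k$ put $\beta=1/(3+s)$ and
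\[
u=\chi(x_1/k)\,\e^{\I kx_1}\chi(2x')\,\phi(k^\beta x'),\qquad E=k^2+e_0k^{2\beta}.
\]
The function $\phi(k^\beta x')$ is an eigenfunction of $-\Delta_{x'}+2k|x'|^{1+s}$ with eigenvalue $e_0k^{2\beta}$. So $((D+A)^2-E)u$ consists of $b^2u$ and of terms in which a cutoff is differentiated. Each derivative of $\chi(x_1/k)$ gains a factor $k^{-1}$, and the terms coming from $\chi(2x')$ are $O(k^{-\infty})$. Thus $\|((D+A)^2-E-\I)u\|_2\lesssim\|u\|_2$. On the other hand,
\[
\frac{\|u\|_q}{\|u\|_2}\approx k^{\left(\frac{n-1}{3+s}-1\right)\left(\frac12-\frac1q\right)} .
\]
This is unbounded as $k\to\infty$, because $s<n-4$ and $q>2$. Finally, $u$ is a compactly supported $H^2$ function, so mollification produces counterexamples in $\cD$. \qed

\end{document}
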